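# Long-Time Tails and Non-Analytic Hydrodynamics for Lattice Gases

Claude

*Autonomous unpublished manuscript*

**Abstract:** Benois, Esposito and Marra proved that the equilibrium fluctuations of a three-dimensional thermal lattice gas follow the linearized Navier–Stokes equations on the diffusive scale. We determine the first correction to their covariance. For small wave number $k$ and times of order $|k|^{-2}$, the covariance of the conserved fields is $\exp t[iE(k)-D(k)+\Lambda(k)]+o(|k|^{1/2})$. Here $E$ is the Euler matrix, $D$ is the Green–Kubo matrix, and $\Lambda$ is explicit and homogeneous of degree $5/2$. For a gas conserving mass, momentum and energy, $\Lambda$ does not vanish at a generic equilibrium. This proves, for these models, the non-analytic dispersion relations predicted by Ernst and Dorfman, and excludes a Burnett expansion. The main step is a proof of the mode-coupling formula for the memory kernel, pointwise in time and uniformly in $k$. At $k=0$ it gives the Alder–Wainwright $t^{-3/2}$ tail of the stress autocorrelation. No small parameter is assumed.

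**Key Words:** Lattice gases, long-time tails, mode coupling, Navier–Stokes equations.

**MSC Classification:** 60K35, 82C22.

## 1. Introduction.

This paper concerns the first correction to linearized hydrodynamics for the three-dimensional lattice gases of [EMY2] and [BEM1]. In these models particles with finitely many velocities perform asymmetric exclusion walks, with drift equal to their velocity, and collide on the sites. It was shown in [BEM2] that, once the Euler waves are removed, the equilibrium fluctuations of the conserved quantities converge on the diffusive scale to an Ornstein–Uhlenbeck process. For the Fourier transform $S(k,t)$ of their covariance, this amounts to
$$S(k,t)\approx e^{tM(k)},\qquad M(k)=iE(k)-D(k),\qquad k\to0,\quad t\sim|k|^{-2},$$
with $E$ linear and $D$ quadratic in $k$. The Chapman–Enskog method suggests that the next term in the exponent is cubic in $k$, as in the Burnett equations.

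Mode-coupling theory predicts otherwise. After its linear part is subtracted, a current $f$ should behave on large scales like a quadratic function of the conserved fields, with coefficients given by the Hessian $f''$ of its equilibrium value. If these fields are treated as Gaussian, Wick's rule gives for the correlation of two currents at wave number $k$
$$\frac12\int\frac{d^3p}{(2\pi)^3}\ \mathrm{tr}\big[g''e^{tM(p)}f''e^{tM(k-p)}\big].\tag{1.1}$$
At $k=0$ this decays like $t^{-3/2}$. It is the long-time tail discovered numerically for hard spheres in [AW] and computed in [EHL].

For $k\ne0$, a mode of frequency $\omega(k)$ is coupled to pairs of modes that travel with a group velocity $\nabla\omega_b(p)$. The detuning $\Omega=\omega(k)-k\cdot\nabla\omega_b(p)$ is of order $|k|$, and
$$\int_0^\infty t^{-3/2}(e^{-i\Omega t}-1)\,dt=-2\sqrt\pi\,(i\Omega)^{1/2}.\tag{1.2}$$
The transport coefficients should therefore be corrected at order $|k|^{1/2}$, and the dispersion relations at order $|k|^{5/2}$. This is the prediction of Ernst and Dorfman [ED]; see [PR] for a review. With a single conserved quantity $\Omega=0$ and the effect is absent. In a fluid it is caused by sound.

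We prove that (1.1) gives the memory kernel of the lattice gas up to $o(t^{-3/2})$, uniformly in $k$, and we deduce the $|k|^{5/2}$ law with its coefficient. In particular, the covariance in the central limit theorem converges at the exact rate $\varepsilon^{1/2}$, where $\varepsilon$ is the scale parameter.

The difficulty is the one met in [BEM2]: the Euler and Navier–Stokes terms act on different time scales, and no change of frame removes the former. Correlations spread ballistically, so they cannot be localized in diffusive boxes. We use instead weights in Fourier space, which commute with the Euler waves. We commute the generator with the operator that removes one conserved mode of wave number $p$ from an observable. This controls a norm with weight $|p|^{-1}$, which is square integrable in three dimensions. The resulting inequalities are critical. We close them with local correctors in low degree, and with a second commutation in high degree.

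The known results in dimension $d\ge3$ give finiteness of the transport coefficients and the limiting equations [EMY1], [EMY2], [LY], [CLO], [BEM1], [BEM2]. For $d=2$ the viscosity diverges [LRY], and the superdiffusive limit of asymmetric exclusion was recently identified [Mou]. Sharp $t^{-d/2}$ relaxation of local observables is known for reversible systems [JLQY], [GY]. A $t^{-d/2}$ current tail was computed in [BBO] for harmonic crystals with noise, where the moment equations close. Projections on quadratic conserved quantities give lower bounds on diffusion [D]. We know of no earlier proof of the stress tail or of the $|k|^{5/2}$ law for a momentum-conserving gas.

Several tools are borrowed. Polynomial weights in the degree come from [LY] and [SVY], the memory equation from [Mo], Fourier splitting from [Sch], and the averaging of Euler waves from [EP] and [BEM2]. The commutation is modelled on the pull-through formula of quantum field theory [BFS].

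Section 2 describes the model and Section 3 states the results. In Section 4 we derive the dispersion relations from the mode-coupling formula. That formula is proved in Section 6, using the estimates of Section 5. The Appendix contains the averaging lemma and an example.

## 2. Model and linearized hydrodynamics.

Let $\mathcal V\subset\mathbb R^3$ be finite, and let $\chi>0$ satisfy $2\chi\ge\max_{v,\alpha}|v_\alpha|$. Let $\mathcal Q$ be a set of quadruples $\zeta=(v,v_*,v',v'_*)$ of distinct velocities, stable under the exchange of $(v,v_*)$ with $(v',v'_*)$. Configurations are $\eta\in\{0,1\}^{\mathbb Z^3\times\mathcal V}$, and the generator is
$$\mathcal Lf=\sum_{x,v}\sum_{|e|=1}\big(\chi+\tfrac12e\cdot v\big)\eta(x,v)\big[f(\eta^{x,x+e,v})-f(\eta)\big]+\sum_{x}\sum_{\zeta\in\mathcal Q}\big[f(\eta^{x,\zeta})-f(\eta)\big].$$
Here $\eta^{x,y,v}$ exchanges $\eta(x,v)$ and $\eta(y,v)$. The configuration $\eta^{x,\zeta}$ replaces the occupations $(1,1,0,0)$ of $\zeta$ at $x$ by $(0,0,1,1)$, and equals $\eta$ otherwise. We write $P_t$ for the semigroup and $\tau_x$ for the translations.

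Let $\mathcal I$ be the space of collision invariants, that is, of functions $\varphi$ with $\varphi(v)+\varphi(v_*)=\varphi(v')+\varphi(v'_*)$ on $\mathcal Q$. Put $\kappa=\dim\mathcal I$. For $\lambda\in\mathcal I$, the Bernoulli product measure with densities $\varrho_v=(1+e^{-\lambda(v)})^{-1}$ is invariant. We fix one such measure $\mu$, with expectation $\mathbb E$ and $L^2$ norm $\|\cdot\|_\mu$. The collisions are symmetric in $L^2(\mu)$, and the adjoint $\mathcal L^*$ is obtained by reversing the drifts. Set
$$\bar\eta=\eta-\varrho,\quad\sigma_v^2=\varrho_v(1-\varrho_v),\quad h_1=\sigma^2(1-2\varrho),\quad h_2=\sigma^2(1-6\sigma^2).$$

Choose orthonormal functions $I_\beta=\sum_v\varphi_\beta(v)\bar\eta(0,v)$, $\beta\le|\mathcal V|$, such that $\varphi_1,\dots,\varphi_\kappa$ span $\mathcal I$. The vector $I=(I_1,\dots,I_\kappa)$ collects the conserved quantities. The indices $\beta>\kappa$ are called *fast*.

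Let $\mathcal G$ be the space of mean zero local functions $R$ with $\sum_x\mathbb E[R\,\tau_xI]=0$. Let $\mathcal G_0$ consist of the real $R\in\mathcal G$ for which each term of this sum vanishes. For local $f$, we denote by $f''$ the Hessian at $\mathbf m=0$ of $\mathbf m\mapsto\mathbb E_{\mathbf m}f$, where $\mathbb E_{\mathbf m}$ refers to the invariant product measure with $\mathbb E_{\mathbf m}I=\mathbf m$.

For $\alpha=1,2,3$ and $\beta,\nu\le\kappa$ define $E_\alpha^{\beta\nu}=\sum_vv_\alpha h_1\varphi_\beta\varphi_\nu$ and
$$w^\beta_\alpha=\sum_vv_\alpha\varphi_\beta(v)\Big[\tfrac12(1-2\varrho_v)\big(\bar\eta(0,v)+\bar\eta(e_\alpha,v)\big)-\bar\eta(0,v)\bar\eta(e_\alpha,v)\Big]-\tfrac12\big[E_\alpha(I+\tau_{e_\alpha}I)\big]_\beta .$$
Then $w_\alpha^\beta\in\mathcal G_0$, and a direct computation gives
$$\mathcal LI=\chi\Delta I-\sum_\alpha(1-\tau_{-e_\alpha})\big[w_\alpha+\tfrac12E_\alpha(I+\tau_{e_\alpha}I)\big].\tag{2.1}$$
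For $\mathcal L^*I$ the sum has the opposite sign. The Euler matrix $E(k)=\sum_\alpha k_\alpha E_\alpha$ is real and symmetric.

*Waves*

For $i=(x,v)$ let $\xi_i=\bar\eta_i/\sigma_v$. The products $\xi_A=\prod_{i\in A}\xi_i$ form an orthonormal basis, and we write $u=\sum_Au(A)\xi_A$. The degree operator is $\mathcal N\xi_A=|A|\xi_A$. Let $\partial_i\xi_A=\xi_{A\setminus\{i\}}$ if $i\in A$, and $\partial_i\xi_A=0$ otherwise. These operators commute, have norm one, and satisfy $\sum_i\partial_i^*\partial_i=\mathcal N$. Put $\partial_A=\prod_{i\in A}\partial_i$. Every operator acting on finitely many variables is a linear combination of the $\partial_A^*\partial_B$, because $1,\partial,\partial^*,\partial^*\partial$ span the $2\times2$ matrices.

Let $\mathcal S$ be the Fréchet space of functions $u$ such that $\sum_A(1+\max_{(x,v)\in A}|x|)^j|u(A)|^2<\infty$ for all $j$. The generator is continuous on $\mathcal S$. We use the standard finite speed of propagation [Li]: for local $f$ and $R\ge C(1+t)$, the function $P_tf$ is within $Ce^{-R}$, in supremum norm, of a function of the variables in $[-R,R]^3$. Hence $t\mapsto P_tf$ is $C^1$ in $\mathcal S$, with seminorms of polynomial growth.

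For $k\in\mathbb T^3=[-\pi,\pi]^3$ and $u\in\mathcal S$, the *wave* $u^{[k]}$ is the formal sum $\sum_xe^{ik\cdot x}\tau_xu$, with its constant term discarded. Its coefficients satisfy $U(A+y)=e^{ik\cdot y}U(A)$. On the space $\mathcal S_k$ of these waves put $\langle V,U\rangle=\sum\overline{V(A)}U(A)$, where the sum runs over nonempty sets modulo translations. Then
$$\langle V,u^{[k]}\rangle=\sum_{A\neq\emptyset}\overline{V(A)}u(A),\qquad\langle g^{[k]},f^{[k]}\rangle=\sum_xe^{ik\cdot x}\,\mathrm{Cov}(\bar g,\tau_xf).\tag{2.2}$$
This scalar product is the limit per unit volume of the covariance of the corresponding sums over large boxes. So $P_t$ is a contraction semigroup on the completion of $\mathcal S_k$, with adjoint $P_t^*$, and its Dirichlet form is the usual one per unit volume.

With $d_\alpha(k)=1-e^{-ik_\alpha}$ and $M_0(k)=i\sum_\alpha E_\alpha\sin k_\alpha-\chi|d(k)|^2$, equation (2.1) reads
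$$\mathcal LI^{[k]}=M_0(k)I^{[k]}-\overline{d(k)}\cdot w^{[k]},\qquad\mathcal L^*I^{[k]}=\overline{M_0(k)}I^{[k]}+\overline{d(k)}\cdot w^{[k]}.\tag{2.3}$$
From now on, integrals over wave numbers use Lebesgue measure divided by $(2\pi)^3$.

## 3. Memory kernel and results.

The covariance of the conserved fields in the stationary process is
$$S(k,t)^{\beta\nu}=\sum_xe^{ik\cdot x}\,\mathbb E[I_\beta\,\tau_xP_tI_\nu]=\langle I_\beta^{[k]},P_tI_\nu^{[k]}\rangle .$$
Let $\mathsf P$ be the orthogonal projection on the span of $I^{[k]}_1,\dots,I^{[k]}_\kappa$, and let $\mathsf Q=1-\mathsf P$. By (2.3), $\mathsf{QLQ}$ is a dissipative finite rank perturbation of $\mathcal L$, where we write $\mathsf{QLQ}$ for $\mathsf Q\mathcal L\mathsf Q$. For $f,g\in\mathcal G_0$ define
$$U_t=e^{t\mathsf{QLQ}}f^{[k]},\qquad C_k(g,f;t)=\langle g^{[k]},U_t\rangle .$$
We have $U_t=P_tf^{[k]}-\int_0^tP_{t-s}\mathsf P\mathcal LU_s\,ds$ and $\|\mathsf P\mathcal LU_s\|\le C|k|$. Therefore
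$$U_t=u_{t,k}^{[k]},\qquad u_{t,k}=P_tf+O(|k|)\ \text{ in }\mathcal S,\tag{3.1}$$
locally uniformly in $t$, and $u_{t,k}$ is $C^1$ in $t$. In particular $C_0(g,f;t)=\sum_x\mathbb E[g\,\tau_xP_tf]$ is the ordinary Green–Kubo integrand.

Solving for the component $\mathsf QP_tI^{[k]}$ with (2.3) gives the exact equation
$$\dot S(k,t)=M_0(k)S(k,t)-\int_0^t\mathcal K_k(s)S(k,t-s)\,ds,\qquad\mathcal K_k(s)^{\beta\nu}=\sum_{\alpha,\gamma}d_\alpha\overline{d_\gamma}\,C_k(w_\alpha^\beta,w_\gamma^\nu;s).\tag{3.2}$$
The Green–Kubo matrix and the linearized Navier–Stokes symbol are
$$D(k)^{\beta\nu}=\chi|k|^2\delta_{\beta\nu}+\int_0^\infty C_0(k\cdot w^\beta,k\cdot w^\nu;t)\,dt,\qquad M(k)=iE(k)-D(k).$$
The integral converges absolutely by Theorem 3.3 below. The reflection $x\to-x$ exchanges $\mathcal L$ and $\mathcal L^*$ and maps $w_\alpha$ to $\tau_{-e_\alpha}w_\alpha$, so $D(k)$ is real and symmetric. Dissipativity gives $D(k)\ge\chi|k|^2$. Everything we prove for $\mathcal L$ also holds for $\mathcal L^*$, with $\overline M$ in place of $M$.

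Write $E(q)=\sum_b\omega_b(q)\pi_b(q)$ with distinct eigenvalues $\omega_b$, and put $\Pi_qB=\sum_b\pi_bB\pi_b$. Outside an algebraic cone of measure zero the multiplicities are locally constant and the $\omega_b$ are smooth. Differentiating $E\pi_b=\omega_b\pi_b$ there gives
$$\pi_b(q)E(y)\pi_b(q)=\big(y\cdot\nabla\omega_b(q)\big)\pi_b(q).\tag{3.3}$$
Define
$$N_b(q)=\pi_be^{-\pi_bD(q)\pi_b},\qquad\mathcal B_b(k,q)^{\beta\nu}=\tfrac12\mathrm{tr}\big[(k\cdot w^\beta)''N_b(q)(k\cdot w^\nu)''N_b(q)\big],$$
$$\Lambda(k)=2\sqrt\pi\sum_b\int_{\mathbb R^3}\mathcal B_b(k,q)\,\big[i\big(E(k)-k\cdot\nabla\omega_b(q)\big)\big]^{1/2}dq,\tag{3.4}$$
with the principal square root. The matrices $\mathcal B_b$ are nonnegative and bounded by $C|k|^2e^{-2\chi|q|^2}$. Hence $\Lambda$ is continuous and positively homogeneous of degree $5/2$. Our main result is the following.

**Theorem 3.1.** *For every $T>0$, as $k\to0$,*
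$$\sup_{0\le t\le T|k|^{-2}}\big\|S(k,t)-\exp t[iE(k)-D(k)+\Lambda(k)]\big\|=o(|k|^{1/2}).\tag{3.5}$$
*For fixed $k\in\mathbb R^3\setminus\{0\}$ and $t\geq 0$, as $\varepsilon\to0$,*
$$e^{-itE(k)/\varepsilon}S(\varepsilon k,\varepsilon^{-2}t)=\exp t\big[-\Pi_kD(k)+\sqrt\varepsilon\,\Pi_k\Lambda(k)\big]+o(\sqrt\varepsilon).\tag{3.6}$$

The leading term in (3.6) has the form of the limiting covariance in [BEM2].

Call the gas *thermal* if $\mathcal V$ is invariant under the symmetries of the cube, $\mathcal I$ has the basis $1,v_1,v_2,v_3,|v|^2$, and $\lambda$ is an affine function of $|v|^2$. Call it *nondegenerate* if the three sums
$$\sum_v|v|^2h_1,\qquad\sum_vv_1^2v_2^2\,h_2,\qquad\sum_v(v_1^2-v_2^2)^2h_2\tag{3.7}$$
are nonzero. Lemma A.2 gives an example, which is nondegenerate at almost every such $\lambda$.

**Theorem 3.2.** *For a nondegenerate thermal gas, $E(k)$ has eigenvalues $0$ and $\pm c|k|$, with $c>0$. Let $k\ne0$, and let $u_\pm$ be real unit eigenvectors for the two simple eigenvalues $\pm c|k|$. Then*
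$$u_\pm\cdot S(\varepsilon k,\varepsilon^{-2}t)u_\pm=\exp t\Big[\pm\frac{ic|k|}{\varepsilon}-u_\pm\cdot D(k)u_\pm+\sqrt\varepsilon\,(1\pm i)\Lambda_\pm(k)\Big]+o(\sqrt\varepsilon),$$
*with $\Lambda_\pm(k)>0$. If $u\neq0$ is a momentum direction orthogonal to $k$, then $\mathrm{Re}\,u\cdot\Lambda(k)u>0$. Moreover, the shear stress $f=\sum_\beta u_\beta\,k\cdot w^\beta$ satisfies $\lim_{t\to\infty}t^{3/2}C_0(f,f;t)\in(0,\infty)$.*

Terms of degree three or more in $k$ would change (3.6) only by $O(\varepsilon)$. So no Burnett equation describes the first correction.

The main ingredient is the following theorem, which holds for all the gases of Section 2.

**Theorem 3.3 (Mode-coupling formula).** *Let $f,g\in\mathcal G_0$. Uniformly in $k\in\mathbb T^3$,*
$$\|\mathcal NU_t\|\le C(1+t)^{-3/4},\qquad|C_k(g,f;t)|\le C(1+t)^{-3/2},\tag{3.8}$$
*and, as $t\to\infty$,*
$$C_k(g,f;t)=\frac12\int_{\mathbb R^3}\mathrm{tr}\big[g''e^{tM(p)}f''e^{tM(k-p)}\big]dp+o(t^{-3/2}).\tag{3.9}$$

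**Corollary 3.4 (Long-time tails).** *If $t\to\infty$ and $tk\to y\in\mathbb R^3$, in particular if $k=0$, then*
$$t^{3/2}C_k(g,f;t)\longrightarrow\frac12\sum_b\int_{\mathbb R^3}e^{iy\cdot\nabla\omega_b(q)}\,\mathrm{tr}\big[g''N_b(q)f''N_b(q)\big]dq .$$

## 4. The dispersion relations.

In this section we assume Theorem 3.3 and prove the other results.

*Proof of Corollary 3.4.* Put $p=q/\sqrt t$ in (3.9). The integrand is bounded by $Ce^{-\chi|q|^2}$, and
$$tM(p)=i\sqrt tE(q)-D(q),\qquad tM(k-p)=-i\sqrt tE(q)+iE(y)-D(q)+o(1).$$
By Lemma A.1 and (3.3), for almost every $q$ the two exponentials are, up to $o(1)$,
$$\sum_be^{i\sqrt t\omega_b}N_b\qquad\text{and}\qquad\sum_{b'}e^{-i\sqrt t\omega_{b'}}e^{iy\cdot\nabla\omega_{b'}}N_{b'}.$$
For $b\ne b'$ the phase $\omega_b-\omega_{b'}$ is a nonzero multiple of $|q|$ on almost every ray. These terms vanish in the limit, by the Riemann–Lebesgue lemma. The terms $b=b'$ give the result. ∎

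For times much shorter than $|k|^{-1}$ we need to compare different wave numbers.

**Lemma 4.1.** $|C_k(g,f;t)-C_0(g,f;t)|\le C|k|(1+t)^{-1/2}$.

*Proof.* Let $x(A)\in\mathbb Z^3$ be the coordinatewise minimum of the positions in $A$, and put $JU(A)=e^{-ik\cdot x(A)}U(A)$. This is a unitary map from $\mathcal S_k$ to $\mathcal S_0$ that commutes with $\mathcal N$ and $\mathsf Q$. Also $\|Jf^{[k]}-f^{[0]}\|\le C|k|$, and the same holds for $g$.

Since $\mathcal L1=\mathcal L^*1=0$, the generator is a sum of terms $c_{AB}\partial_A^*\partial_B$ with bounded coefficients, with $A$ and $B$ nonempty, and with $A\cup B$ of bounded diameter. Such a term changes $x(\cdot)$ by a bounded amount. A set with $n$ elements is the source or the target of at most $Cn$ terms. The Schur test gives
$$\|(J\mathcal LJ^{-1}-\mathcal L)U\|\le C|k|\,\|\mathcal NU\| .$$
Let $V_t=P_t^*g^{[0]}$. By (3.8) for $\mathcal L$ and $\mathcal L^*$,
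$$\Big|\frac d{ds}\langle V_{t-s},JU_s\rangle\Big|\le C|k|(1+t-s)^{-3/4}(1+s)^{-3/4}.$$
The integral over $[0,t]$ is at most $C|k|(1+t)^{-1/2}$. The values of $\langle V_{t-s},JU_s\rangle$ at $s=t$ and $s=0$ are $C_k$ and $C_0$, up to $C|k|(1+t)^{-3/4}$. ∎

*Proof of Theorem 3.1.* We first show that
$$\int_0^\infty\mathcal K_k(s)e^{-isE(k)}ds=D(k)-\chi|k|^2-\Lambda(k)+o(|k|^{5/2}).\tag{4.1}$$
By compactness we may take $k=\varepsilon\ell$ with $\varepsilon\to0$ and unit vectors $\ell\to\ell_0$. By (3.8), replacing $d_\alpha\overline{d_\gamma}$ with $k_\alpha k_\gamma$ costs $O(\varepsilon^3)$. Let $\tilde C_k(t)$ be the matrix $C_k(\ell\cdot w^\beta,\ell\cdot w^\nu;t)$. The left side of (4.1), minus $D(k)-\chi|k|^2$, then equals
$$\varepsilon^{5/2}\int_0^\infty\varepsilon^{-3/2}\big[\tilde C_k(s/\varepsilon)e^{-isE(\ell)}-\tilde C_0(s/\varepsilon)\big]ds+O(\varepsilon^3).$$
By (3.8) and Lemma 4.1 the integrand is bounded by $C\min(s^{-1/2},s^{-3/2})$. By Corollary 3.4 it converges to
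$$s^{-3/2}\sum_b\int\mathcal B_b(\ell_0,q)\big[e^{-is(E(\ell_0)-\ell_0\cdot\nabla\omega_b(q))}-1\big]dq .$$
Dominated convergence and (1.2) give (4.1).

Next, $\|S\|\le1$ and $\|\mathcal K_k(s)\|\le C|k|^2(1+s)^{-3/2}$. So (3.2) yields $\|\dot S-iE(k)S\|\le C|k|^2$, and therefore
$$\|S(k,t-s)-e^{-isE(k)}S(k,t)\|\le C|k|^2s .$$
Insert this in (3.2), extend the integral to infinity, and use (4.1) together with $M_0=iE-\chi|k|^2+O(|k|^3)$. We obtain
$$\|\dot S-(M+\Lambda)S\|\le o(|k|^{5/2})+C|k|^4t^{1/2}+C|k|^2(1+t)^{-1/2}.$$
The integral of the right side up to $T|k|^{-2}$ is $o(|k|^{1/2})$. For small $k$ the matrix $M+\Lambda$ is dissipative, so Duhamel's formula gives (3.5). Lemma A.1 then gives (3.6). ∎

*Proof of Theorem 3.2.* Split $\mathbb R^5=\mathbb R^3\oplus\mathbb R^2$ into momenta and scalars. By cubic symmetry, $E(k)=c(k\otimes\mathbf s+\mathbf s\otimes k)$ for a unit scalar vector $\mathbf s$, and $c>0$ by the first condition in (3.7). Thus $u_\pm=(k/|k|,\pm\mathbf s)/\sqrt2$, and the kernel of $E(k)$ contains the momenta orthogonal to $k$.

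Let $u$ be a real eigenvector with eigenvalue $\omega$ and momentum part $\bar u\ne0$. Put $F=(\sum_\beta u_\beta\,k\cdot w^\beta)''$. Then
$$u\cdot\Lambda(k)u=\sqrt\pi\sum_b\int\mathrm{tr}[FN_bFN_b]\,\big[i(\omega-k\cdot\nabla\omega_b(q))\big]^{1/2}dq .\tag{4.2}$$
The trace is nonnegative, and it is positive exactly when $\pi_bF\pi_b\neq0$.

Up to an affine function of $\mathbf m$, the value $\mathbb E_{\mathbf m}w_\alpha^\beta$ is $\sum_vv_\alpha\varphi_\beta\sigma_v^2(\mathbf m)$. The second derivative of $\sigma_v^2$ in $\lambda(v)$ is $h_2(v)$. If $\mathbf m$ is a pure momentum, symmetry shows that $\lambda$ changes by a positive multiple of $\mathbf m\cdot v$, plus $|\mathbf m|^2$ times an affine function of $|v|^2$, plus $O(|\mathbf m|^3)$. The scalar part of $u$ contributes only to the mixed block of $F$, by parity. Hence the momentum block of $F$ is, up to a multiple of the identity, a positive multiple of
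$$\sum_vh_2(v)\,(v\cdot Yv)\,v\otimes v,$$
where $Y\neq0$ is the traceless symmetric part of $\bar u\otimes k$. This map multiplies the off-diagonal part of $Y$ by twice the second sum in (3.7), and the diagonal part by half the third. So the momentum block of $F$ is nonzero.

For $u=u_\pm$, this block has a nonzero restriction to $q^\perp$ for almost every $q$. The term of (4.2) with $\omega_b=0$ is therefore nonzero. Since $|\nabla\omega_b|\le c$, all square roots in (4.2) are nonnegative multiples of $1\pm i$. This gives $\Lambda_\pm>0$, and the stated formula follows from (3.6).

For $u=(\bar u,0)$ with $\bar u\perp k$, the mixed block of $F$ vanishes by parity. The scalar block is proportional to $\bar u\cdot k=0$. On the sound eigenvectors of $E(q)$, the form $F$ thus equals $q\cdot Fq/2|q|^2$, which is nonzero almost everywhere. So is $k\cdot\nabla\omega_b=\pm c\,k\cdot q/|q|$. The last two claims follow from (4.2) and Corollary 3.4. ∎

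## 5. Energy estimates and correctors.

All constants below are uniform in the wave numbers. For a mean zero local function $G$ put $G(\partial)=\sum_AG(A)\partial_A$, so that $\mathbb E[G(\partial)u]=\mathbb E[Gu]$. This operator maps waves into $\mathcal S$. Define $\hat G(p):\mathcal S_k\to\mathcal S_{k-p}$ by
$$\hat G(p)U=\sum_xe^{-ip\cdot x}(\tau_xG)(\partial)U=(G(\partial)U)^{[k-p]}.$$
These operators commute and annihilate waves of degree one. Parseval's identity gives
$$\int\|\hat G(p)U\|^2dp\le\|G(\partial)U\|_\mu^2\le C_G\|\mathcal N^{1/2}U\|^2,\tag{5.1}$$
and, for $U$ of degree $n\ge2$,
$$n\|U\|^2=\sum_{\beta\le|\mathcal V|}\int\|\hat I_\beta(p)U\|^2dp .\tag{5.2}$$

Let $\mathsf T_{ij}$ exchange $\eta_i$ and $\eta_j$, where $i$ and $j$ have the same velocity, and let $\mathsf T_{\alpha,v}=\mathsf T_{(0,v),(e_\alpha,v)}$. Set
$$\mathcal E(U)=\sum_{\alpha,v}\|(\mathsf T_{\alpha,v}-1)U\|_\mu^2+\sum_{\beta>\kappa}\|(\mathcal N+1)^{-1/2}I_\beta(\partial)U\|_\mu^2 .$$
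Different degrees are orthogonal for this form. For $U\in\mathcal S_k$ of degree one,
$$|k|^2\|U\|^2+\|\mathsf QU\|^2\le C\mathcal E(U).\tag{5.3}$$

**Lemma 5.1.** *Let $U$ be a wave of degree $n$, let $R\in\mathcal G$, and let $y\in\mathbb Z^3$. Then*
$$\|R(\partial)U\|_\mu^2\le C_R\,n\,\mathcal E(U),\qquad\|(I_\beta-\tau_yI_\beta)(\partial)U\|_\mu^2\le C(|y|^2+n)\mathcal E(U).\tag{5.4}$$
*If $n\ge2$ and $0<\delta\le1$, then*
$$\int_{|q|>\delta}\|\hat I(q)U\|^2dq+\sum_{\beta>\kappa}\int\|\hat I_\beta(q)U\|^2dq\le C(\delta^{-2}+n)\mathcal E(U).\tag{5.5}$$

*Proof.* Fix $i$ and put $u(j)=\|\partial_i\partial_jU\|_\mu$ for $j\ne i$. This function vanishes at infinity. For neighbours $j,j'\ne i$ with the same velocity,
$$|u(j)-u(j')|\le\|\partial_i(\mathsf T_{jj'}-1)U\|_\mu .$$
In $\mathbb Z^3$ with one point removed, the effective resistance to infinity is uniformly bounded, since every vertex is the apex of an octant avoiding that point. So $\sup u^2$ is at most a constant times the Dirichlet sum of $u$. Translating each bond to the origin, we get, uniformly in $i\neq j$,
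$$\|\partial_i\partial_jU\|_\mu^2\le Cn\sum_{\alpha,v}\|(\mathsf T_{\alpha,v}-1)U\|_\mu^2 .\tag{5.6}$$

For $i,j$ of equal velocity write $U=U_\emptyset+U_i\xi_i+U_j\xi_j+U_{ij}\xi_i\xi_j$, with coefficients independent of $\eta_i,\eta_j$. Then $(\mathsf T_{ij}-1)U=(U_i-U_j)(\xi_j-\xi_i)$, and
$$\|(\partial_i-\partial_j)U\|_\mu^2=\tfrac12\|(\mathsf T_{ij}-1)U\|_\mu^2+2\|\partial_i\partial_jU\|_\mu^2 .\tag{5.7}$$
An exchange at distance $|y|$ is a product of $O(|y|)$ nearest neighbour exchanges, which are unitary. This proves the second bound in (5.4). The first follows because $R$ is a combination of monomials of degree at least two, translates of fast $I_\beta$, and differences $I_\beta-\tau_yI_\beta$.

For (5.5), apply (5.1) to $I_\beta-\tau_yI_\beta$ and average over a cube of side $C/\delta$. The average of $|1-e^{iq\cdot y}|^2$ is at least one when $|q|>\delta$. ∎

**Lemma 5.2.** *For each $a\in\mathbb R$ there are $n_a\ge1$ and $c_a>0$ such that $\phi=(\mathcal N+n_a)^a$ satisfies*
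$$\mathrm{Re}\,\langle\phi U,\phi\mathcal LU\rangle\le-c_a\,\mathcal E(\phi U)\qquad\text{for all waves }U.$$

*Proof.* The Dirichlet form is
$$\mathcal D(U)=\frac\chi2\sum_{\alpha,v}\|(\mathsf T_{\alpha,v}-1)U\|_\mu^2+\sum_\zeta c_\zeta\|\Psi_\zeta U\|_\mu^2,\qquad c_\zeta>0,$$
where $\Psi_\zeta U$ is the difference of the values of $U$ at the occupations $(1,1,0,0)$ and $(0,0,1,1)$ of $\zeta$ at the origin. Freezing $\eta_i$ at the value $s$ is the operator $1+(\xi_i(s)-\xi_i)\partial_i$. Therefore
$$\Psi_\zeta=\ell_\zeta(\partial)+\sum_{|B|\ge2}b_B\,\partial_B,$$
where the $b_B$ are functions of these four variables and $\ell_\zeta$ is the signed sum of the four $\xi_i/\sigma_i$. By the definition of $\mathcal I$, the $\ell_\zeta$ span the same space as the fast $I_\beta$. With (5.6) this gives $\mathcal E\le C\mathcal D$, and $\mathcal D\le Cn\mathcal E$ in degree $n$.

Let $V=\phi U=\sum V_n$, and let $\mathcal L_s,\mathcal L_a$ be the symmetric and antisymmetric parts of $\mathcal L$. With $\gamma=\phi(n')/\phi(n)$,
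$$\mathrm{Re}\langle\phi U,\phi\mathcal LU\rangle=-\mathcal D(V)+\mathrm{Re}\sum_{n<n'\le n+4}\big\langle V_{n'},[(\gamma+\gamma^{-1}-2)\mathcal L_s+(\gamma-\gamma^{-1})\mathcal L_a]V_n\big\rangle .$$
Put $e=\mathcal E(V_n)+\mathcal E(V_{n'})$. By the Schwarz inequality, $|\langle V_{n'},\mathcal L_sV_n\rangle|\le Cne$.

The operator $\mathcal L_a$ is the sum over bonds of $\frac12v_\alpha(\eta_i-\eta_j)(\mathsf T_{ij}-1)$. The part of this term that raises the degree maps $U$ to $v_\alpha\sigma_v\xi_i\xi_j(U_i-U_j)$. So (5.6) gives $|\langle V_{n'},\mathcal L_aV_n\rangle|\le C\sqrt n\,e$.

The two coefficients are $O((n+n_a)^{-2})$ and $O((n+n_a)^{-1})$ respectively. The sum is thus at most $C_an_a^{-1/2}\mathcal E(V)$, and it suffices to take $n_a$ large. ∎

We write $\|U\|_a=\|\phi U\|$ and $|U|_a=\mathcal E(\phi U)^{1/2}$. For $R\in\mathcal G$ and any mean zero local $G$,
$$\int\|\hat R(p)U\|_a^2dp\le C|U|_{a+1/2}^2,\qquad\int|\hat G(p)U|_a^2dp\le C|U|_{a+1}^2 .\tag{5.8}$$
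The first bound follows from (5.1) and (5.4). For the second, (5.7) bounds $\mathcal E(V)$ by a finite sum of terms $\|R(\partial)V\|_\mu^2$ with $R\in\mathcal G$ of degree one. If $U$ has degree $n$, then
$$\int\|R(\partial)\hat G(p)U\|_\mu^2dp\le\sum_x\|(\tau_xG)(\partial)R(\partial)U\|_\mu^2\le Cn^2\mathcal E(U).$$

Define also
$$\mathcal Y_a(W)^2=\|W\|_a^2+\int|q|^{-2}\|\hat I(q)W\|_a^2\,dq .$$
For $W,V\in\mathcal S_k$ with $\mathsf PW=0$,
$$|\langle W,V\rangle|\le C_a\,\mathcal Y_a(W)\,|V|_{-a}.\tag{5.9}$$
In degree one this follows from (5.3). In degree $n\geq2$, polarize (5.2) and apply the Schwarz inequality. The conserved components are handled by $\int|q|^2\|\hat I(q)V\|^2dq\le Cn\mathcal E(V)$, which follows from (5.4), and the fast components by the definition of $\mathcal E$.

**Lemma 5.3.** *For a mean zero local function $G$,*
$$\hat G(p)\mathcal L=\mathcal L\hat G(p)+\widehat{\mathcal L^*G}(p)+\mathsf K_G(p),\qquad\sup_p\|\mathsf K_G(p)U\|_a\le C|U|_{a+1}.$$
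*Moreover $\mathbb E[G(\partial)\mathcal LU]=\mathbb E[(\mathcal L^*G)(\partial)U]$.*

*Proof.* The commutator $[G(\partial),\mathcal L]$ acts on finitely many variables, so it equals $\sum_A\partial_A^*R_A(\partial)$ for some local functions $R_A$. Taking expectations gives $R_\emptyset=\mathcal L^*G$ and the last claim.

The commutator annihilates constants. It also annihilates the sum $\Sigma$ of $\tau_xI_\beta$ over a large box, for $\beta\le\kappa$. Indeed, $G(\partial)\Sigma$ is constant, and $\mathcal L\Sigma$ depends only on variables near the boundary of the box. Hence $\sum_A\mathbb E[R_A]\xi_A=0$ and $\sum_A\mathbb E[R_A\Sigma]\xi_A=0$, so that every $R_A$ belongs to $\mathcal G$.

Put $\mathsf K_G(p)U=\sum_{A\ne\emptyset}(\partial_A^*R_A(\partial)U)^{[k-p]}$. By (2.2), (5.1) and (5.4),
$$|\langle V,\mathsf K_G(p)U\rangle|\le\sum_{A\neq\emptyset}|\langle\partial_AV,R_A(\partial)U\rangle_\mu|\le C\|V\|_{-a}|U|_{a+1}.\qquad∎$$

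Now let $U_t$ be as in Section 3, and put
$$H_t(p)=|p|^{-1}\hat I(p)U_t,\qquad\|H\|_a^2=\int\|H(p)\|_a^2dp,\qquad|H|_a^2=\int\big(|H(p)|_a^2+|p|^2\|H(p)\|_a^2\big)dp .$$
By (3.1) and the integrability of $|p|^{-2}$, these quantities are finite, and bounded uniformly in $k$ on bounded time intervals. Since $\hat I(p)\mathsf P=0$, Lemma 5.3 and (2.1) give
$$\partial_tH=(\mathcal L+M_0(p))H+|p|^{-1}\big(d(p)\cdot\hat w(p)+\mathsf K_I(p)\big)U .\tag{5.10}$$
By (5.8) and Lemma 5.3, the last term has $\|\cdot\|_a$ norm at most $C|U|_{a+1}$. The Hermitian part of $M_0(p)$ is at most $-c|p|^2$. Lemma 5.2 therefore yields
$$\frac d{dt}\|U\|_a^2\le-c|U|_a^2,\qquad\frac d{dt}\|H\|_a^2\le-c|H|_a^2+C\|H\|_a|U|_{a+1}.\tag{5.11}$$

The same computation provides a weighted form of the fluctuation–dissipation decomposition of [LY] and [EMY2].

**Lemma 5.4.** *Let $m\ge3$ and let $\theta>0$ be small. There are functions $\psi_\alpha^\beta,r_\alpha^\beta\in\mathcal G_0$ and matrices $M_\psi(p)=iE(p)-D_\psi(p)+O(|p|^3)$, with $D_\psi$ quadratic in $p$, such that $\Phi_p=I+d(p)\cdot\psi$ satisfies*
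$$\widehat{\mathcal L^*\Phi_p}(p)=M_\psi(p)\hat I(p)+d(p)\cdot\hat r(p).\tag{5.12}$$
*For all sufficiently small $p$, we have $\mathcal Y_m(r^{\beta[p]}_\alpha)\le\theta$ and $\|e^{tM_\psi(p)}\|\le1$ for $t\ge0$. If the Green–Kubo integrals converge absolutely, then $D_\psi\to D$ as $\theta\to0$.*

*Proof.* For $0<z\le\theta$ let $W_z=\int_0^\infty e^{-zt}P_t^*w^{[0]}dt$, a vector with components in $\mathcal S_0$. Then $\mathsf PW_z=0$ and $w^{[0]}+\mathcal L^*W_z=zW_z$. Lemma 5.2 and (5.4) give, for every $a$,
$$z\|W_z\|_a^2+|W_z|_a^2\le C_a .$$
The function $H_z=|p|^{-1}\hat I(p)W_z$ solves the resolvent version of (5.10) for $\mathcal L^*$, with the additional source $|p|^{-1}\hat I(p)w^{[0]}$. By dissipativity,
$$z\|H_z\|_m\le C+C|W_z|_{m+1}\le C .$$

Thus $zW_z$ is bounded in the Hilbert norm $\mathcal Y_m$ and tends to zero in every norm $\|\cdot\|_a$. By (5.1), any weak limit of $zH_z$ vanishes after multiplication by $|p|$, and so is zero. Hence $zW_z\to0$ weakly for $\mathcal Y_m$. By Mazur's lemma, some convex combination $W$ of the $W_z$ satisfies $\mathcal Y_m(w^{[0]}+\mathcal L^*W)<\theta/2$ in each component. Truncating $W$ to sets of bounded diameter, we find $\psi$ with components in $\mathcal G_0$ that satisfies the same bound, with $\psi^{[0]}$ as close to $W$ as we wish.

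Let $r$ be $w+\mathcal L^*\psi$ with its components along all $\tau_xI_\nu$, $\nu\le\kappa$, removed. Then $r^{[0]}=w^{[0]}+\mathcal L^*\psi^{[0]}$, and $\mathcal Y_m(r^{[p]})$ is continuous in $p$. By (2.3), equation (5.12) holds with
$$M_\psi(p)^{\beta\nu}=M_0(p)^{\beta\nu}-\sum_{\alpha,\gamma}d_\alpha(p)\overline{d_\gamma(p)}\,\langle\psi_\alpha^{\beta[p]},w_\gamma^{\nu[p]}\rangle .$$
So $D_\psi(p)-\chi|p|^2$ is, up to $\theta|p|^2$, a convex combination of the matrices $\int_0^\infty e^{-zt}C_0(p\cdot w^\beta,p\cdot w^\nu;t)\,dt$ with $z\le\theta$. These have nonnegative symmetric part. The remaining claims follow. ∎

## 6. The mode-coupling formula.

For mean zero local functions $G_j$, a wave $V\in\mathcal S_k$, and $p_1+\dots+p_n=k$, define
$$[G_1,\dots,G_n;V]=\mathbb E\big[G_1(\partial)\hat G_2(p_2)\cdots\hat G_n(p_n)V\big].$$
This is invariant under permutations of the *legs* $(G_j,p_j)$, and only finitely many degrees of $V$ contribute to it. By (5.1), (5.4) and (5.8), for every $a$,
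$$\int|[G_1,\dots,G_n;V]|^2dp_2\cdots dp_n\le\begin{cases}C\|V\|_a^2&\text{always},\\ C|V|_a^2&\text{if some }G_j\in\mathcal G.\end{cases}\tag{6.1}$$
By (5.2), the functions $(n!)^{-1/2}[I_{\beta_1},\dots,I_{\beta_n};V]$, with all $n\geq 1$ and $\beta_j\le|\mathcal V|$, represent $V$ isometrically in an $L^2$ space.

Fix an integer $m\ge3$ and $0<\rho\le m^{-1/2}$. Let $B_n$ be the set where all $|p_j|\le\rho$, and put
$$\|\Gamma\|_\rho^2=\int_{B_n}|p_n|^{-2}|\Gamma|^2dp_2\cdots dp_n,\qquad\Gamma^n_t=[I,\dots,I;U_t]\in(\mathbb C^\kappa)^{\otimes n},$$
$$Z_t^2=\int_{|p|\le\rho}\int_{|q|\le\rho/\sqrt m}\|\hat I(q)H_t(p)\|_{-1/2}^2\,dq\,dp .$$
The first lemma reduces the norms of $U$ and $H$ to these low frequency quantities.

**Lemma 6.1.** *With constants independent of $m$ and $\rho$,*
$$\|U\|_1^2\le C\rho^2\|H\|_0^2+C\rho^{-2}|U|_1^2,\tag{6.2}$$
$$\|H\|_0^2\le\sum_{n=2}^m\|\Gamma^n\|_\rho^2+CZ^2+C\rho^{-2}|H|_0^2 .\tag{6.3}$$
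*The same bounds hold for the part of $U$ of degree at least three, without the term $n=2$.*

*Proof.* We argue degree by degree. For (6.2), use (5.3) in degree one. In degree $n\ge2$, multiply (5.2) by $n$ and apply (5.5) with $\delta=\rho/\sqrt n$.

In (6.3), the region $|p|>\rho$ is bounded by $\rho^{-2}|H|_0^2$. For $|p|\le\rho$, let $V$ be the component of $H(p)$ of degree $l$. If $l\ge m$, then (5.2) and (5.5) with $\delta=\rho/\sqrt m$ give
$$\|V\|^2\le\frac1l\int_{|q|\le\delta}\|\hat I(q)V\|^2dq+C\rho^{-2}\mathcal E(V),$$
and the first term contributes at most $CZ^2$.

If $l<m$, use the isometric representation of $V$. The part where some leg is fast or has wave number larger than $\rho$ is bounded, by a union bound, by the left side of (5.5) with $\delta=\rho$. For $l=1$ use (5.3) instead. This part is at most $C\rho^{-2}\mathcal E(V)$. The rest contributes at most $\|\Gamma^{l+1}\|_\rho^2$. ∎

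High degrees are controlled by a second commutation, which gains a factor $m^{-1/2}$.

**Lemma 6.2.** *For $0\le t_0\le t$, with constants independent of $m$ and $\rho$,*
$$Z_t\le C_{t_0}\rho^2+C\int_{t_0}^t\big(m^{-1/2}\rho|H|_0+\rho^{3/2}|H|_{1/2}+\rho^{1/2}|U|_1\big)ds .$$

*Proof.* By (5.10) and Lemma 5.3, the function $\hat I(q)H(p)$ evolves under $\mathcal L+M_0(p)+M_0(q)$, which is dissipative for $\|\cdot\|_{-1/2}$. There are four source terms:
$$d(q)\cdot\hat w(q)H(p),\qquad\frac{d(p)}{|p|}\cdot\hat w(p)\,|q|H(q),\qquad\mathsf K_I(q)H(p),\qquad\frac1{|p|}\hat I(q)\mathsf K_I(p)U .$$
We measure them in the norm that defines $Z$. The first two are at most $Cm^{-1/2}\rho|H|_0$, by (5.8). The third is at most $C\rho^{3/2}|H|_{1/2}$, by Lemma 5.3. The fourth is at most $C\rho^{1/2}|U|_1$, by (5.1) in $q$, Lemma 5.3, and $\int_{|p|\le\rho}|p|^{-2}dp=C\rho$.

Finally, $\hat I(q)\hat I(p)U_{t_0}$ is bounded in $p,q,k$ by (3.1). Hence $Z_{t_0}\le C_{t_0}\rho^2$. ∎

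For low degrees we use the correctors of Lemma 5.4. Let $\mathbb M_\psi$ be the sum over $j$ of $M_\psi(p_j)$ acting on the $j$-th tensor factor. Constants with the index $\psi$ may also depend on $m$.

**Lemma 6.3.** *For $2\le n\le m$, for $\rho$ small enough depending on $\psi$, and for $0\le t_0\le t$,*
$$\begin{aligned}\|\Gamma^n_t-e^{(t-t_0)\mathbb M_\psi}\Gamma^n_{t_0}\|_\rho\le{}&C_{\psi,t_0}\rho^{3/2}+C_\psi\big(\rho\|H_t\|_0+\|U_t\|_0\big)\\&+\int_{t_0}^t\big[(C_m\theta\rho+C_\psi\rho^{3/2})|H|_0+C_\psi\rho^{1/2}|U|_1\big]ds .\end{aligned}$$

*Proof.* Let $\tilde\Gamma_t=[\Phi_{p_1},\dots,\Phi_{p_n};U_t]$, and expand each $\Phi_p=I+d(p)\cdot\psi$. We use the following rule throughout. If the last leg is $I$, the weight $|p_n|^{-1}$ turns $\hat I(p_n)U$ into $H(p_n)$. If the last leg carries a factor $d(p_n)$, that factor cancels the weight. Every other factor $d$ is at most $\rho$.

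With (6.1), this rule gives $\|\tilde\Gamma_t-\Gamma_t^n\|_\rho\le C_\psi(\rho\|H_t\|_0+\|U_t\|_0)$. At time $t_0$ all the brackets are bounded by (3.1), and $\|1\|_\rho\le C\rho^{(3n-5)/2}$. So the difference at that time is at most $C_{\psi,t_0}\rho^{3/2}$.

It remains to estimate $\partial_t\tilde\Gamma-\mathbb M_\psi\tilde\Gamma$, since $e^{t\mathbb M_\psi}$ is a contraction. The last leg annihilates $\mathsf P\mathcal LU$. We move $\mathcal L$ to the left by Lemma 5.3, and write (5.12) as
$$\widehat{\mathcal L^*\Phi_p}(p)=M_\psi\hat\Phi_p+d\cdot\hat r-M_\psi\,d\cdot\hat\psi,\qquad M_\psi(p)=O(|p|).$$
Three kinds of error terms appear.

(i) *One leg is $d\cdot r$ and all the others are $I$.* Place the leg $r$ first. For any wave $V$, the bounds (5.9) and (5.8) give
$$\int_{|p_1|\le\rho}|[r,I,\dots,I;V]|^2\le C_m\theta^2\int|\hat I(p_2)\cdots\hat I(p_{n-1})V|_{-m}^2\le C_m\theta^2|V|_0^2,$$
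where the bracket has $n-1$ legs. If $r$ is not on the weighted leg, take $V=H(p_n)$. If it is, its factor $d$ cancels the weight, and we write one of the other legs as $\hat I(p_j)U=|p_j|H(p_j)$ with $|p_j|\le\rho$. In both cases the term is at most $C_m\theta\rho|H|_0$.

(ii) *The other terms without $\mathsf K$.* Each contains a leg in $\mathcal G$ and at least two factors of size $O(|p_j|)$. By the rule above and (6.1), it is at most $C_\psi(\rho^2|H|_0+\rho|U|_1)$.

(iii) *The terms*
$$\mathbb E\big[\Phi_{p_1}(\partial)\hat\Phi_{p_2}\cdots\hat\Phi_{p_{j-1}}\mathsf K_{\Phi_{p_j}}(p_j)\hat\Phi_{p_{j+1}}\cdots\hat\Phi_{p_n}U\big],\qquad2\le j\le n .$$
Integrate the square over $p_2,\dots,p_{j-1}$ using (6.1) with $a=-m$, and then apply Lemma 5.3 at fixed $p_j$. If $j=n$, the remaining integral of $|p_n|^{-2}$ is $C\rho$, and the term is at most $C_\psi\rho^{1/2}|U|_1$. If $j<n$, the integral over $p_j$ gives $C\rho^3$, and (5.8) handles $p_{j+1},\dots,p_{n-1}$. Since $|p_n|^{-1}\hat\Phi_{p_n}U=H(p_n)+O(1)\hat\psi(p_n)U$, the term is at most $C_\psi\rho^{3/2}(|H|_0+|U|_1)$.

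Duhamel's formula concludes the proof. ∎

*Proof of (3.8).* Fix $T\ge1$ and $k$. Let $\Theta\ge1$ be the smallest number such that
$$t\|H_t\|_0^2+t^2\|U_t\|_1^2+\int_1^ts|H_s|_0^2\,ds\le\Theta^2t^{1/2},\qquad1\le t\le T.\tag{6.4}$$
It is finite. We show that it is bounded independently of $T$ and $k$.

*Step 1: consequences of (6.4).* By (5.11), $\|U_t\|_7\le C$. Interpolation gives
$$\|U_t\|_2\le C\|U_t\|_1^{5/6}\|U_t\|_7^{1/6}\le C\Theta^{5/6}t^{-5/8}.$$
By (5.11) and the Schwarz inequality, $\int_t^{2t}|U|_2\,ds\le Ct^{1/2}\|U_t\|_2$. Summing over dyadic intervals, and doing the same for $H$ with (6.4), we get for $1\le t_0\le t\le T$
$$\int_{t_0}^t|U|_2\,ds\le C\Theta^{5/6}t_0^{-1/8},\qquad\int_1^t|H|_0\,ds\le C\Theta t^{1/4}.$$
The second inequality of (5.11) with $a=1$ now gives $\sup_{[1,T]}\|H\|_1\le C\Theta$ and $\int_1^T|H|_1^2ds\le C\Theta^2$. Since $|H|_{1/2}^2\le C|H|_0|H|_1$, it follows that $\int_1^t|H|_{1/2}\,ds\le C\Theta t^{3/8}$.

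Take $\rho=(K/t)^{1/2}$ with $K\geq1$, and $t\le T$ large enough depending on $K,m,\psi$. Lemmas 6.2 and 6.3 become
$$t^{1/4}Z_t\le C_K\big(m^{-1/2}\Theta+t_0^{-1/8}\Theta^{5/6}\big)+C_{K,t_0}t^{-1/8}\Theta,\tag{6.5}$$
$$t^{1/4}\|\Gamma_t^n-e^{(t-t_0)\mathbb M_\psi}\Gamma^n_{t_0}\|_\rho\le C_{K,m}\theta\,\Theta+C_{K,\psi}t_0^{-1/8}\Theta^{5/6}+C_{K,\psi,t_0}t^{-1/8}\Theta .\tag{6.6}$$
We also have
$$\|\Gamma^n_{t_0}\|_\rho\le C_{m,t_0}\rho^{(3n-5)/2}.\tag{6.7}$$

*Step 2: a differential inequality.* Let $\Psi=t\|H\|_0^2+t^2\|U\|_1^2$. By (5.11) and Young's inequality,
$$\Psi'\le-ct|H|_0^2-ct^2|U|_1^2+C\|H\|_0^2+2t\|U\|_1^2 .$$
Apply (6.2) with $\rho^2=K_0/t$ and $K_0$ large. This absorbs the last term at the price of a larger $C$. Then apply (6.3) with $\rho^2=K/t$ and $K$ large. For $t\ge\max(K_0,mK)$ we obtain
$$\Psi'+ct|H|_0^2\le C\Big(\sum_{n=2}^m\|\Gamma^n_t\|_\rho^2+Z_t^2\Big),$$
where $K$, $c$ and $C$ do not depend on $m$, $\theta$, $T$ or $k$.

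*Step 3: conclusion.* Insert (6.5)–(6.7) with $t_0=1$, and integrate from a large time $t_1$. On $[1,t_1]$ the left side of (6.4) is bounded by a constant depending only on $t_1$. We find
$$\Theta^2\le C_{t_1}+\big(Cm^{-1}+C_m\theta^2+C_\psi t_1^{-1/4}\big)\Theta^2+C_\psi\Theta^{5/3}.$$
Choose first $m$, then $\theta$ and $\psi$, and then $t_1$, so that the bracket is at most $1/2$. Then $\Theta$ is bounded, which is the first estimate in (3.8).

Let $V_t=e^{t\mathsf Q\mathcal L^*\mathsf Q}g^{[k]}$. The second estimate follows from
$$C_k(g,f;t)=\langle V_{t-s},U_s\rangle,\qquad0\le s\le t,\tag{6.8}$$
with $s=t/2$. ∎

*Proof of (3.9).* Now (6.4)–(6.7) hold for all large times with a fixed $\Theta$, and $D$ is well defined. All limits below are uniform in $k$.

*Step 1: the conserved Hessian.* For local $u$ we have $\mathbb E_{\mathbf m}u=\sum_Au(A)\prod_{i\in A}\mathbb E_{\mathbf m}\xi_i$. Also $\mathbb E_{\mathbf m}I_\beta=O(|\mathbf m|^2)$ for fast $\beta$, because $I_\beta$ is orthogonal to $I$. Hence there are fixed matrices $c_\beta$ such that
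$$u''=[I,I;u^{[0]}](0,0)+\sum_{\beta>\kappa}c_\beta\langle I_\beta^{[0]},u^{[0]}\rangle .$$
The right side is continuous on $\mathcal S$. It vanishes on $\mathcal Lu$ for local $u$, since all the measures involved are invariant, and by density it vanishes on $\mathcal L\mathcal S$. So it takes the value $f''$ at $P_{t_0}f$. By (3.8), the sum over fast indices is then $O(t_0^{-3/4})$. On $B_2$ we have $|k|\le2\rho$, so (3.1) gives
$$\limsup_{\rho\to0}\ \sup_{B_2}|\Gamma^2_{t_0}-f''|\le Ct_0^{-3/4}.\tag{6.9}$$

*Step 2: the low frequencies.* Fix $K$ and $m$, and let $\rho=(K/t)^{1/2}$. Put
$$\mathcal U_t(p)=e^{tM(p)}f''e^{tM(k-p)} .$$
For $|p|\le\rho$, both $M$ and $M_\psi$ generate contractions, so
$$\|e^{(t-t_0)M_\psi(p)}-e^{tM(p)}\|\le K\sup_{|\ell|=1}\|D_\psi(\ell)-D(\ell)\|+C_{K,\psi,t_0}t^{-1/2}.$$
In (6.5) and (6.6) let $t\to\infty$, then $t_0\to\infty$, then $\theta\to0$. Using (6.7), (6.9), Lemma 5.4 and the symmetry of $M$, we get
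$$t^{1/4}\|\Gamma_t^2-\mathcal U_t\|_\rho\to0,\qquad t^{1/4}\|\Gamma^n_t\|_\rho\to0\ \ (3\le n\le m),\qquad\limsup t^{1/4}Z_t\le C_Km^{-1/2}.\tag{6.10}$$

*Step 3: the remaining frequencies.* Regard $2^{-1/2}\mathcal U_s$ as an element $\mathbf U_s$ of the $L^2$ space in which waves are represented, supported on two conserved legs. We claim that
$$t^{1/2}\int_{t/3}^{2t/3}\|U_s-\mathbf U_s\|^2ds\to0 .\tag{6.11}$$
By (5.11) and (6.4), on this interval $\int|U|_1^2ds\le Ct^{-3/2}$ and $\int|H|_0^2ds\le Ct^{-1/2}$. Take $\rho=(K/s)^{1/2}$ and split the norm into four parts.

- On $B_2$ with both legs conserved, the squared norm is at most $\rho^2\|\Gamma_s^2-\mathcal U_s\|_\rho^2=o(s^{-3/2})$.
- Outside $B_2$, the squared norm of $\mathbf U_s$ is at most $Ce^{-\chi K}s^{-3/2}$.
- By (5.3) and (5.5), the rest of $U_s$ in degrees one and two has squared norm at most $C\rho^{-2}|U|_1^2$.
- For degrees at least three, use (6.2) with $\rho$, and then (6.3) and (6.10) with $\rho'=(K'/s)^{1/2}$. The squared norm is at most
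$$C\rho^{-2}|U|_1^2+C\frac K{K'}|H|_0^2+\Big(\frac{KC_{K'}}m+o(1)\Big)s^{-3/2}.$$

The upper limit in (6.11) is thus at most $C(K^{-1}+K/K'+KC_{K'}/m)$. Letting $m$, $K'$ and $K$ tend to infinity, in this order, proves the claim.

The same argument applies to $V_s$, with the profile $\mathbf V_s$ built from $\overline M$ and $g''$. Average (6.8) over $s\in[t/3,2t/3]$. All four norms are $O(t^{-3/4})$ there, so by (6.11) we may replace $U_s$ and $V_{t-s}$ by their profiles, with an error $o(t^{-3/2})$. Since $M$, $f''$ and $g''$ are symmetric,
$$\langle\mathbf V_{t-s},\mathbf U_s\rangle=\frac12\int_{\mathbb T^3}\mathrm{tr}\big[g''e^{tM(p)}f''e^{tM(k-p)}\big]dp$$
for every $s$. Extending the integral to $\mathbb R^3$ changes it by an exponentially small amount. This proves (3.9) and completes the proof of Theorem 3.3. ∎

## Appendix

The first lemma is a quantitative form of the averaging used in [EP] and [BEM2].

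**Lemma A.1.** *Let $E=\sum_b\omega_b\pi_b$ be a Hermitian matrix with distinct eigenvalues $\omega_b$, and let $\Pi B=\sum_b\pi_bB\pi_b$. Uniformly for bounded $B$ and bounded $t\geq0$, as the real number $\omega$ tends to $\pm\infty$,*
$$e^{t(i\omega E+B)}=e^{it\omega E}e^{t\Pi B}+O(|\omega|^{-1}).$$

*Proof.* Put $Y=\sum_{b\ne b'}\pi_bB\pi_{b'}/\big(i(\omega_b-\omega_{b'})\big)$, so that $[iE,Y]=B-\Pi B$. Then
$$(1+Y/\omega)(i\omega E+B)-(i\omega E+\Pi B)(1+Y/\omega)=O(|\omega|^{-1}).$$
Both generators have exponentials of norm at most $e^{t\|B\|}$, and $\Pi B$ commutes with $E$. Duhamel's formula gives the result. ∎

The velocity set of [BEM2] consists of $(\pm1,\pm1,\pm1)$ and the permutations of $(\pm\varpi,\pm1,\pm1)$, with all collisions that conserve momentum and energy. Theorems 3.1 and 3.3 apply for every $\varpi$. If $\varpi$ is irrational, the coefficient of $\varpi$ in each component of the momentum is conserved separately, and must be included among the $I_\beta$. The following choice has exactly five invariants.

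**Lemma A.2.** *For $\varpi=3$ and $\lambda$ affine in $|v|^2$, the gas is thermal. It is nondegenerate when all $\varrho_v\le1/5$, and for almost every such $\lambda$.*

*Proof.* Collisions that exchange one coordinate between two particles show that every invariant has the form $\sum_\alpha\phi_\alpha(v_\alpha)$, with $\phi_\alpha$ defined on $\{\pm1,\pm3\}$. Consider the collision
$$(3,1,1),\ (-1,1,1)\ \longrightarrow\ (1,3,1),\ (1,-1,1)$$
and its images under the symmetries of the cube. They show that all second differences of all the $\phi_\alpha$ coincide. So $\mathcal I$ is spanned by $1$, the $v_\alpha$ and $|v|^2$.

If all $\varrho_v\le1/5$, then $h_1$ and $h_2$ are positive, and so are the sums (3.7). These sums are analytic in the two parameters of $\lambda$, so they vanish only on a null set. ∎
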